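# Diophantine exponents of algebraic power series in positive characteristic are rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the irrationality exponent of every algebraic Laurent series over a field of characteristic $p$ is rational. This answers a question of Kim, Thakur and Voloch. The same holds for the exponent of every nondegenerate system of linear forms with algebraic coefficients, and so for the exponents $w_n$ and $\lambda_n$. Over a finite field we show that the exceptions to Roth's inequality lie in finitely many computable Frobenius families. This gives an algorithm that finds the irrationality exponent whenever it exceeds $2$.

## 1. Introduction

Let $k$ be a field of characteristic $p>0$, and put $K=k(T)$ and $K_\infty=k((1/T))$. Write $|f|=2^{\deg f}$. The degree of a vector is the largest degree of its coordinates. "Algebraic" means algebraic over $K$. The irrationality exponent of $\alpha\in K_\infty\setminus K$ is
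$$\mu(\alpha)=\limsup_{\deg y\to\infty}\frac{-\deg(\alpha-z/y)}{\deg y},\tag{1}$$
where $y,z\in k[T]$ are coprime.

### Previous results

Let $\alpha$ be algebraic of degree $d\ge2$. It is called *hyperquadratic* if it is a Möbius transform over $K$ of $\alpha^{p^i}$ for some $i\ge1$.

- Mahler [M2] proved $\mu(\alpha)\le d$ and showed that equality can occur with $d>2$. So Roth's theorem fails.
- Following Osgood [Os], Lasjaunias and de Mathan [LM] proved $\mu(\alpha)\le\lfloor d/2\rfloor+1$ when $\alpha$ is not hyperquadratic.
- Following Voloch [V1], de Mathan [dM] proved that $\mu(\alpha)$ is rational when $\alpha$ is hyperquadratic.
- Schmidt [Sc] and Thakur [Th] showed that every rational number $\ge2$ occurs as an exponent over a finite field. Ooto [Oo] showed that every rational number $>2n-1$ occurs as $w_n(\alpha)$ and as $w_n^*(\alpha)$.
- Firicel [Fi] bounded $\mu(\alpha)$ in terms of an automaton generating $\alpha$, and computed it in several examples.

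Kim, Thakur and Voloch [KTV, §0.2] asked whether $\mu(\alpha)$ can be irrational. The problem is also recorded as open in [Ad, §5.1.2] and [Oo, §2]. To my knowledge, de Mathan's theorem is the best previous result on it.

### New results

Call an $m\times n$ matrix $\Theta$ over $K_\infty$ *nondegenerate* if $\Theta y\notin k[T]^m$ for all nonzero $y\in k[T]^n$. Writing $\langle\cdot\rangle$ for the fractional part, put
$$\omega(\Theta)=\limsup_{\deg y\to\infty}\frac{-\deg\langle\Theta y\rangle}{\deg y}.$$

**Theorem 1.** *Let $k$ be any field of characteristic $p$. If $\Theta$ is nondegenerate and has algebraic entries, then $\omega(\Theta)$ is rational.*

We have $\mu(\alpha)=1+\omega(\alpha)$. The simultaneous exponent $\lambda_n(\alpha)$ is $\omega$ of the column $(\alpha,\dots,\alpha^n)$. Mahler's exponent $w_n(\alpha)$ is $\omega$ of the corresponding row if $n<d$, and equals $d-1$ otherwise. With the theorem of Schmidt and Thakur, this gives:

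**Corollary.** *For irrational algebraic $\alpha$, the numbers $\mu(\alpha)$, $w_n(\alpha)$ and $\lambda_n(\alpha)$ are rational. Over a finite field, the set of irrationality exponents of irrational algebraic series is exactly $\mathbb Q\cap[2,\infty)$.*

Over $k=\mathbb F_q$ we prove more. Let $L$ be the Galois closure of $K(\alpha)/K$. Enlarge $q$ so that the places of $L$ above $\infty$ have degree one; this does not change the continued fraction of $\alpha$. Let $s$ be the number of these places and $g$ the genus of $L$. A *Frobenius family* is a sequence
$$\frac{a_1u_1^Q+\dots+a_ru_r^Q}{b_1u_1^Q+\dots+b_ru_r^Q}$$
with fixed $a_i,b_i,u_i\in L$, where $Q$ runs over the large powers of $q$.

**Theorem 2.** *Let $\alpha\in\mathbb F_q((1/T))$ be irrational and algebraic, with $q,g,s$ as above.*

*(a) For every $\varepsilon>0$, all but finitely many reduced fractions with $|\alpha-z/y|\le|y|^{-2-\varepsilon}$ lie in a union of at most $q(g+3)/\varepsilon+2$ Frobenius families.*

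*(b) Every limit point greater than $2$ of the quotient in (1) has the form $2+a/b$, with positive integers $a,b$ and $a\le 2g-2+s$.*

*(c) There is an algorithm which, given $\alpha$ and a rational $\varepsilon>0$, computes these families and either certifies $\mu(\alpha)\le2+\varepsilon$ or returns $\mu(\alpha)$ exactly.*

*(d) If $\mu(\alpha)>2$, there is a constant $C$ such that all reduced fractions with $\deg y\ge1$ satisfy*
$$-\deg(\alpha-z/y)\le\mu(\alpha)\deg y+C\sqrt{\deg y}.$$
*In general the last term cannot be replaced by $o(\sqrt{\deg y})$.*

Finally, let $w_n^*(\alpha)$ be the supremum of the $w$ such that $0<|\alpha-\beta|\le H(\beta)^{-w-1}$ holds for algebraic $\beta$ of degree at most $n$ and arbitrarily large height. Here $H(\beta)$ is the largest absolute value of a coefficient of the primitive minimal polynomial of $\beta$.

**Theorem 3.** *If $\alpha\in K_\infty$ is algebraic and $w_n^*(\alpha)>2n-1$, then $w_n^*(\alpha)$ is rational.*

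With Ooto's construction, it follows that over a finite field the values above $2n-1$ taken by $w_n$, or by $w_n^*$, at algebraic series are exactly the rationals above $2n-1$.

We do not treat smaller values of $w_n^*$, and we do not give a procedure deciding whether $\mu(\alpha)=2$.

### Method

Our strategy resembles that of Firicel [Fi], who builds on a method of Adamczewski and Cassaigne. She finds one approximation by the pigeonhole principle and reproduces it at every scale $p^i$, using the self-similarity given by Christol's theorem. She controls the common factors of the resulting fractions, and then compares an arbitrary fraction with them. This determines $\mu(\alpha)$ when the initial approximation is good enough.

We use finitely many initial approximations instead of one, and reproduce them by applying Frobenius to one factor of $L\otimes L$. The resulting approximations are so closely spaced that every exceptional fraction must be one of them. An intersection estimate controls the common factors.

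Three tools are borrowed. Functions $\sum a_iu_i^Q$ and Lemma 1 come from the Stepanov–Bombieri method [Bo]. Lemma 2 uses the Hodge index theorem as in Weil's bound for curves. Proposition 4 uses two coefficient spaces of nearly equal dimension, as in Steinmetz's method (see [Wa]).

## 2. Setting and two lemmas

Assume that $k$ is perfect. Algebraic elements of $K_\infty$ are then separable over $K$, because $T$ is not a $p$-th power in $K_\infty$. Let $L$ be a finite Galois extension of $K$ inside an algebraic closure of $K_\infty$. Let $\Gamma$ be its group, $\ell$ its degree and $g$ its genus. Let $X$ be the smooth projective curve with function field $L$.

Let $S$ be the set of places above $\infty$, and assume that they have degree one. Put $s=|S|$ and let $e$ be their ramification index, so that $\ell=es$. For $v\in S$ put $\deg_v=-\operatorname{ord}_v/e$. The embedding of $L$ singles out a place $v_0$, and we write $\deg=\deg_{v_0}$.

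The stabiliser of $v_0$ fixes $L\cap K_\infty$. So for $\theta\in L\cap K_\infty$ and $v=\sigma v_0$, the element $\theta_v=\sigma\theta$ is well defined. For $y,z\in K$ we have
$$\deg_v(\theta_vy-z)=\deg(\theta y-z)\qquad(v\in S).\tag{2}$$

Let $\mathcal O$ be the integral closure of $k[T]$ in $L$. A principal divisor has degree zero, so
$$f\in\mathcal O\ \text{ and }\ \deg_vf<0\text{ for all }v\in S\quad\Longrightarrow\quad f=0.\tag{3}$$

Let $D$ be the polar divisor of $T$ on $X$. For integers $a\ge0$ put
$$A_a=H^0(X,aD)=\{f\in\mathcal O:\deg_vf\le a\text{ for all }v\in S\}.$$
These spaces are $\Gamma$-stable. They satisfy $\dim A_a\ge\ell a+1-g$ and $\dim A_{a+c}\le\dim A_a+\ell c$.

For a power $Q$ of $p$ and a $k$-subspace $V\subset L$, put $V^Q=\{u^Q:u\in V\}$. This is a $k$-subspace of the same dimension. Let $R_Q(a,b)$ be the $k$-span of $A_a\cdot A_b^Q$.

**Lemma 1 (valuations).** *Let $Q>\ell a$ and $v\in S$, and let $f_1,\dots,f_\delta$ be a basis of $A_a$. The set $\Sigma_v=\operatorname{ord}_v(A_a\setminus\{0\})$ consists of $\delta$ integers in $[-ea,\ell a-ea]$. If $u_1,\dots,u_\delta\in L$ are not all zero, then*
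$$\operatorname{ord}_v\Big(\sum_i f_iu_i^Q\Big)\in Q\min_i\operatorname{ord}_vu_i+\Sigma_v .$$
*In particular, multiplication $A_a\otimes_kL^Q\to L$ is injective.*

*Proof.* For nonzero $f\in A_a$, the divisor $\operatorname{div}f+aD$ is effective of degree $\ell a$. This gives the interval. Since $v$ has degree one, $A_a$ has a basis with distinct orders at $v$, so $|\Sigma_v|=\delta$.

As $k$ is perfect, changing the basis transforms $(u_i)$ by an invertible matrix over $k$. This preserves $\min\operatorname{ord}_vu_i$, so we may assume that the $f_i$ have distinct orders. These differ by less than $Q$. Hence the nonzero terms $f_iu_i^Q$ have distinct orders, and the least occurs at an index where $\operatorname{ord}_vu_i$ is minimal. ∎

For $\varphi\in\mathbb P^M(L)$, let $h(\varphi)$ be the degree of the pull-back of the hyperplane bundle to $X$. If $\varphi$ has coprime coordinates in $k[T]$, then $h(\varphi)=\ell\deg\varphi$. For $f\in L$ put $h(f)=h(f:1)$.

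Let $X'$ be the curve with function field $L^Q$. It has genus $g$, and the inclusion $L^Q\subset L$ gives a morphism $\pi:X\to X'$ of degree $Q$.

**Lemma 2 (heights).** *Let $Q>\ell a$. Let $\Phi_0,\dots,\Phi_M\in A_a\otimes_k A_b^Q$ be not all zero, with images $\varphi_0,\dots,\varphi_M\in R_Q(a,b)$. Let $d$ be the degree of the pull-back of the hyperplane bundle under $(\Phi_0:\dots:\Phi_M)$ on the generic fibre of $X\times X'\to X$. Then*
$$|h(\varphi_0:\dots:\varphi_M)-dQ|\le C\sqrt Q,$$
*where $C$ depends only on $a,b,\ell,g$.*

*Proof.* We may assume that $k$ is algebraically closed. Put $F_1=\{\mathrm{pt}\}\times X'$ and $F_2=X\times\{\mathrm{pt}\}$. The $\Phi_i$ are sections of a line bundle of degree $\ell b$ on $F_1$ and $\ell a$ on $F_2$.

Remove the fixed part of the linear system they span, and let $Z$ be a member of what remains. Then $Z\cdot F_1=d\le\ell b$, and $d':=Z\cdot F_2$ lies in $[0,\ell a]$. Two general members have no common component. So $Z^2\ge0$, and the base scheme has length at most $Z^2$.

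Let $\Delta$ be the graph of $\pi$. The restriction of $\Phi_i$ to $\Delta\cong X$ is $\varphi_i$. By Lemma 1 these are not all zero. Thus $h(\varphi)$ equals $Z\cdot\Delta$ minus the length of the intersection of $\Delta$ with the base scheme, and
$$0\le Z\cdot\Delta-h(\varphi)\le Z^2 .$$

By the Hodge index theorem [Ha, Exercise V.1.9], the form
$$[Y,Y']=(Y\cdot F_1)(Y'\cdot F_2)+(Y\cdot F_2)(Y'\cdot F_1)-Y\cdot Y'$$
is positive semidefinite. Hence $Z^2\le2dd'$, and $Z^2\ge0$ gives $[Z,Z]\le2dd'$. We have $\Delta\cdot F_1=1$, $\Delta\cdot F_2=Q$ and $\Delta^2=(2-2g)Q$, so $[\Delta,\Delta]=2gQ$. Cauchy–Schwarz gives
$$|dQ+d'-Z\cdot\Delta|\le2\sqrt{gdd'Q}.$$
Therefore $|h(\varphi)-dQ|\le d'+2dd'+2\sqrt{gdd'Q}$. ∎

## 3. Proof of Theorem 2

In this section $k=\mathbb F_q$, the field $L$ is as in Theorem 2, and $Q$ runs over the powers of $q$. This section alone answers the question of Kim, Thakur and Voloch.

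### 3.1. The exponent of a family

Let $F$ be the fraction field of $L\otimes_kL$. Regard the first factor as the field of constants, so that $F$ is the function field of the curve $X_L$ over $L$. Each $v\in S$ is a rational point of $X_L$. If the $f_i$ are linearly independent over $k$, expansion in a local parameter gives
$$\operatorname{ord}_v\sum f_i\otimes u_i=\min_i\operatorname{ord}_vu_i .$$

For $G\in F^\times$, let $d(G)$ be the degree of its polar divisor on $X_L$. For $G\notin L$ put
$$\kappa(G)=\min_{v\in S}\operatorname{ord}_v(G-\alpha_v),\qquad \mu(G)=\frac{s\,\kappa(G)}{d(G)}\in\mathbb Q .$$

The rule $f\otimes u\mapsto fu^Q$ defines a ring homomorphism $\Phi\mapsto\Phi[Q]$ from $L\otimes_kL$ to $L$. Any $G\in F^\times$ is a quotient $\Phi/\Psi$ of elements of some $A_a\otimes A_b$. By Lemma 1, $G[Q]=\Phi[Q]/\Psi[Q]$ is defined and nonzero for large $Q$. It is a Frobenius family.

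The map $u\mapsto u^Q$ is a $k$-isomorphism $L\to L^Q$. So Lemmas 1 and 2 give
$$\operatorname{ord}_vG[Q]=Q\operatorname{ord}_vG+O(1),\qquad h(G[Q])=d(G)Q+O(\sqrt Q),\tag{4}$$
with constants depending on $G$.

**Lemma 3.** *Let $G\in F\setminus L$.*

*(i) For those large $Q$ for which $G[Q]$ is a reduced fraction $z/y\in K$ with $|\alpha-z/y|\le1$, we have*
$$-\deg(\alpha-z/y)=\frac{\kappa(G)}eQ+O(1),\qquad\deg y=\frac{d(G)}\ell Q+O(\sqrt Q).$$
*Consequently $-\deg(\alpha-z/y)=\mu(G)\deg y+O(\sqrt{\deg y})$.*

*(ii) If $\mu(G)>2$, then $G[Q]\in K$ for all large $Q$, and $\mu(\alpha)\ge\mu(G)$.*

*(iii) If $\mu(G)>2$, then $\mu(G)=s\kappa_0/d_0$, where $\kappa_0$ is a positive integer, $d_0$ is the degree of a nonconstant function on $X_{\bar L}$, and*
$$s\kappa_0-2d_0\le2g-2+s.$$

*Proof.* (i) Apply (4) to each $G-\alpha_v$. By (2), $\operatorname{ord}_v(z/y-\alpha_v)=-e\deg(\alpha-z/y)$ for every $v\in S$. This gives the first formula. The second follows from (4), since $h(z/y)=\ell\max(\deg y,\deg z)=\ell\deg y+O(1)$.

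(ii) Let $\sigma\in\Gamma$ act on $F$ by $\sigma\otimes\sigma$. Since $\sigma\alpha_v=\alpha_{\sigma v}$, this action preserves $d$ and $\kappa$. So $G-\sigma G$ vanishes to order at least $\kappa(G)$ at each of $s$ points, and has at most $2d(G)<s\kappa(G)$ poles. Hence $G=\sigma G$.

Since $\sigma(G[Q])=(\sigma G)[Q]$, we get $G[Q]\in K$. As $\kappa(G)\ge1$, (4) shows that $G[Q]\to\alpha$. Now apply (i).

(iii) Over $\bar L$, write $G=G_0^{p^i}$ with $G_0$ separable, of degree $d_0=d(G)/p^i$. The integer $\kappa_0=\min_v\operatorname{ord}_v(G_0-\alpha_v^{1/p^i})$ equals $\kappa(G)/p^i$. The Riemann–Hurwitz inequality gives $2g-2\ge-2d_0+s(\kappa_0-1)$. ∎

### 3.2. Every exceptional fraction lies in a family

For each $j\ge1$, choose $\Phi_j,\Psi_j\in L\otimes A_{j+g}$, not both zero, with
$$\operatorname{ord}_v(\alpha_v\Psi_j-\Phi_j)\ge ej\qquad(v\in S).\tag{5}$$
Such a pair exists. Elements of $L\otimes A_{j+g}$ have order at least $-e(j+g)$ at each $v\in S$, so (5) amounts to $\ell(2j+g)$ linear equations over $L$. The number of unknowns is at least $2\ell(j+g)+2-2g$, which is larger because $\ell\ge2$.

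We have $\Psi_j\ne0$, since otherwise $\Phi_j$ would have zeros and no poles. Multiplying by an element of $k[T]\otimes1$, we may assume $\Phi_j,\Psi_j\in\mathcal O\otimes A_{j+g}$. Put $G_j=\Phi_j/\Psi_j$.

**Proof of (a).** Let $z/y$ be a reduced solution with $H=\deg y$ large. Then $\deg(\alpha y-z)\le-(1+\varepsilon)H$. Let $Q$ be the largest power of $q$ with $(g+3)Q\le\varepsilon H$, and put $j=\lfloor H/Q\rfloor+2$. Then
$$j\le J:=q(g+3)/\varepsilon+2,\qquad H+Q<jQ\le H+2Q .$$

Consider $f=y\Phi_j[Q]-z\Psi_j[Q]\in\mathcal O$. For every $v\in S$,
$$f=(\alpha_vy-z)\,\Psi_j[Q]-y\,(\alpha_v\Psi_j-\Phi_j)[Q].$$
By (2), (4) and (5),
$$\deg_vf\le\max\{-(1+\varepsilon)H+(j+g)Q,\ H-jQ\}+O(1)\le-Q+O(1).$$
The constant is uniform because $j\le J$. Since $Q\to\infty$ with $H$, (3) gives $f=0$ for large $H$. Thus $z/y=G_j[Q]$ with $j\le J$. ∎

If $G_j\in L$, then $G_j[Q]$ does not depend on $Q$. We discard these $j$.

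**Proof of (b).** Let $\rho>2$ be a limit point, and take $0<\varepsilon<\rho-2$. By (a), a sequence of fractions realising $\rho$ has infinitely many terms in one family $G_j[Q]$. Lemma 3(i) gives $\rho=\mu(G_j)$. By Lemma 3(iii), $\rho=2+(s\kappa_0-2d_0)/d_0$ has the stated form. ∎

**Proof of (c).** The series $\alpha$ is given by its minimal polynomial and enough initial terms to distinguish it from the other roots. The field $L$, the places in $S$ and the spaces $A_b$ can be computed by standard algorithms for function fields [He]. For $j\le J$, solve the linear system (5), and compute $d(G_j)$ and $\kappa(G_j)$.

If no $\mu(G_j)$ is at least $2+\varepsilon$, then $\mu(\alpha)\le2+\varepsilon$ by (a) and Lemma 3(i). Otherwise (a) and Lemma 3(i),(ii) give
$$\mu(\alpha)=\max_{j\le J}\mu(G_j).\qquad∎$$

**Proof of the inequality in (d).** Take $0<\varepsilon<\mu(\alpha)-2$. Fractions that do not satisfy the inequality in (a) satisfy (d) trivially. Up to finitely many exceptions, the others lie in families with $\mu(G_j)\le\mu(\alpha)$, and Lemma 3(i) applies. ∎

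### 3.3. The error term in (d) is sharp

This example is modelled on Voloch's series whose exponent is half the degree [V2].

Let $E/\mathbb F_q$ be an elliptic curve with Weierstrass coordinate $x$. Let $M\ge3$ be prime to $p$, with $E[M]\subset E(\mathbb F_q)$. Put $L=\mathbb F_q(E)$ and $T=x\circ[M]$. Then $L/K$ is Galois, and its group consists of the maps $P\mapsto\pm P+R$ with $R\in E[M]$. We have $S=E[M]$, $s=M^2$, $e=2$ and $g=1$.

Take $v_0$ to be the origin and $\alpha=x$. The stabiliser $\{\pm1\}$ of $v_0$ fixes $\alpha$, so $\alpha\in K_\infty$. Its conjugates are $\alpha_R(P)=x(P-R)$, and they generate $L$ over $K$.

The function $G(P,P')=x(P-P')$ has $d(G)=2$ and $\kappa(G)=1$. So $\mu(G)=M^2/2>4$. For any $G'$ with $\mu(G')>2$, Lemma 3(iii) gives $d_0\ge2$ and $s(\kappa_0-1)\le2d_0$. Thus $\mu(G')\le s/2$ if $\kappa_0=1$, and $\mu(G')\le4$ if $\kappa_0\ge2$. Hence $\mu(\alpha)=M^2/2$.

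The function $G[Q]=x\circ(1-\mathrm{Frob}_Q)$ has degree $2\,\#E(\mathbb F_Q)$ on $E$. Writing it as a reduced fraction $z/y$, we get $\deg y=\#E(\mathbb F_Q)/M^2+O(1)$. By Lemma 3(i) and Hasse's theorem, there is a real $\vartheta$ such that, for $Q=q^i$,
$$-\deg(\alpha-z/y)-\mu(\alpha)\deg y=\tfrac12\big(Q-\#E(\mathbb F_Q)\big)+O(1)=\sqrt Q\cos(i\vartheta)+O(1).$$
Since $\cos(i\vartheta)\ge1/2$ for infinitely many $i$, this completes the proof of Theorem 2.

## 4. Exceptional subspaces

We return to the setting of Section 2, with $Q$ any power of $p$. Let $\Theta$ be an $m\times n$ matrix with entries in $A_c\cap K_\infty$, and put $N=m+n$. We use the language of parametric geometry of numbers (compare [RW]).

For $x=(y,z)\in L^n\times L^m$ and an integer $t\ge0$, put
$$B_{v,t}x=\big(y,\ T^t(\Theta_vy-z)\big),\qquad\|x\|_t=\max_{v\in S}\deg_vB_{v,t}x .$$
Write $B_t=B_{v_0,t}$. For $x\in K^N$, all $v$ give the same value, so $\|x\|_t=\deg B_tx$.

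We have $\det B_{v,t}=\pm T^{mt}$. Applying (3) to $\det(x_1,\dots,x_N)$ gives
$$\sum_{i=1}^N\|x_i\|_t\ge mt\quad\text{for $L$-independent }x_1,\dots,x_N\in\mathcal O^N.\tag{6}$$

We use Mahler's reduction lemma [M1]: *a $k[T]$-module spanned by $r$ vectors that are independent over $K_\infty$ has a basis whose degrees sum to the degree of its exterior product.* Indeed, the sum is always at least the degree of the exterior product, with equality when the leading coefficient vectors are independent over $k$. When they are dependent, an elementary operation lowers the sum.

So for each $t$ there is a basis $b_1,\dots,b_N$ of $k[T]^N$ such that the numbers $\nu_i(t)=\|b_i\|_t$ satisfy
$$0\le\nu_1(t)\le\dots\le\nu_N(t),\qquad\sum_i\nu_i(t)=mt .$$
We call such a basis *reduced at $t$*. It has the property
$$x\in\mathcal O^N,\quad x\notin Lb_1+\dots+Lb_{i-1}\quad\Longrightarrow\quad\|x\|_t\ge\nu_i(t).\tag{7}$$
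To see this, replace by $x$ some $b_l$ with $l\ge i$ on which $x$ has a nonzero coefficient, and apply (6). In particular, $\nu_1(t)$ is the least norm of a nonzero vector of $k[T]^N$.

The next proposition builds nearly reduced bases out of Frobenius powers. The excess over the bound (6) is $N(g+3)Q$, and it is essential that this does not depend on $\tau$.

**Proposition 4.** *For every integer $\tau\ge1$ there is an integer $a$ with the following property. For every power $Q>\ell(a+c)$ of $p$, there are $L$-independent vectors $x_1,\dots,x_N\in R_Q(a,\tau)^N$ with*
$$\sum_i\|x_i\|_{\tau Q}\le m\tau Q+N(g+3)Q .$$

*Proof.* Put $a'=a+c$, $\delta=\dim A_a$ and $\delta'=\dim A_{a'}$. Choose $a$ so large that $\delta\ge(1-1/\tau)\delta'$. For $-1\le j\le\tau$ define the $k$-space
$$U_j=\{x\in R_Q(a,\tau)^N:\ \|x\|_{\tau Q}\le jQ+a'\},$$
and let $\rho_j$ be the dimension of its $L$-span. Since $a'<Q$, (3) gives $U_{-1}=0$.

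*Step 1: a lower bound for $\dim U_\tau$.* By Lemma 1,
$$\dim R_Q(a,\tau)=\delta\dim A_\tau\ge\delta(\ell\tau-g).$$
Let $(y,z)\in R_Q(a,\tau)^N$ and $v\in S$. The condition $\deg_vy\le\tau Q+a'$ holds automatically.

Each of the $m$ coordinates of $\Theta_vy-z$ lies in $R_Q(a',\tau)$. Such a coordinate has $\deg_v\le a'$ if it lies in the span of $A_{a'}\cdot V^Q$, where $V=\{u\in A_\tau:\operatorname{ord}_vu\ge0\}$. The codimension of $V$ in $A_\tau$ is at most $e\tau$, so this imposes at most $\delta'e\tau$ linear conditions. Summing over coordinates and places,
$$\dim U_\tau\ge N\delta(\ell\tau-g)-m\ell\tau\delta'\ge\ell\delta'\big(N(\tau-1-g)-m\tau\big).\tag{8}$$

*Step 2: an upper bound.* We claim that
$$\dim U_j-\dim U_{j-1}\le\ell\delta'\rho_j\qquad(0\le j\le\tau).\tag{9}$$
Fix $v\in S$, and filter $U_j$ by $\operatorname{ord}_vB_{v,\tau Q}x$, the least order of a coordinate. Vectors whose leading coefficient vectors in $k^N$ are independent over $k$ are independent over $L$. So each graded piece has dimension at most $\rho_j$.

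Since $T^{\tau Q}\in L^Q$, the coordinates of $B_{v,\tau Q}x$ lie in the span of $A_{a'}\cdot L^Q$. By Lemma 1, their orders lie in $\delta'$ residue classes modulo $Q$.

Passing from $U_j$ to $U_{j-1}$ raises the required order at $v$ by $eQ$. This crosses at most $e\delta'$ nonzero graded pieces, so it imposes at most $e\delta'\rho_j$ conditions. Summing over $v$ proves (9).

*Step 3: choice of the vectors.* From (8) and (9),
$$\sum_{j=0}^\tau\rho_j\ge N(\tau-1-g)-m\tau .$$
The standard basis vectors lie in $U_\tau$, so $\rho_\tau=N$. Let $j_i$ be the least $j$ with $\rho_j\ge i$. Then $\sum_j\rho_j=\sum_i(\tau+1-j_i)$, and hence
$$\sum_ij_i\le m\tau+N(g+2).$$
Choose $L$-independent vectors $x_i\in U_{j_i}$. They satisfy $\|x_i\|_{\tau Q}\le(j_i+1)Q$, which gives the result. ∎

The following statement plays the role of the Subspace Theorem.

**Theorem 5.** *For every $\eta>0$ there is an integer $C$ with the following property. Let $t\ge C$, let $b_1,\dots,b_N$ be reduced at $t$, and suppose that $\nu_{r+1}(t)-\nu_r(t)\ge\eta t$ for some $1\le r<N$. Put $\xi=b_1\wedge\dots\wedge b_r$. Then there is a power $Q$ of $p$ with $t/C\le Q\le Ct$ such that:*

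*(i) the space $Lb_1+\dots+Lb_r$ has a basis in $R_Q(C,C)^N$;*

*(ii) for every linear form $\phi$ on $\bigwedge^rL^N$ with $\phi(\xi)\ne0$,*
$$\deg\phi(\xi)\in\frac Q\ell\,\mathbb Z+O(\sqrt Q),$$
*where the constant depends only on $L,\Theta,\eta,\phi$. The same holds for $\deg\xi$.*

*Proof.* (i) Put $c_0=N(g+4)$. Let $Q$ be the largest power of $p$ with $c_0Q<\eta t$, and let $\tau=\lceil t/Q\rceil$. Then $\tau\le pc_0/\eta+1$, so only finitely many $\tau$ occur.

For large $t$, Proposition 4 gives independent $x_1,\dots,x_N\in R_Q(C,C)^N$ with
$$\sum_i\|x_i\|_t\le\sum_i\|x_i\|_{\tau Q}\le mt+c_0Q .$$
Order them by increasing $\|\cdot\|_t$. One of $x_1,\dots,x_i$ lies outside $Lb_1+\dots+Lb_{i-1}$, so (7) gives $\|x_i\|_t\ge\nu_i(t)$ for every $i$. Since $\sum\nu_i(t)=mt$, it follows that $\|x_i\|_t\le\nu_i(t)+c_0Q$ for every $i$.

For $i\le r$, this bound is less than $\nu_{r+1}(t)$. By (7), the vectors $x_1,\dots,x_r$ lie in $Lb_1+\dots+Lb_r$. They therefore form a basis of it.

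(ii) The vector $\zeta=x_1\wedge\dots\wedge x_r$ is an $L^\times$-multiple of $\xi$, and its coordinates lie in $R_Q(rC,rC)$. The coordinates of $\xi$ are coprime polynomials, because $b_1,\dots,b_r$ is part of a basis of $k[T]^N$. So Lemma 2 gives
$$\ell\deg\xi=h(\xi)=h(\zeta)\in Q\mathbb Z+O(\sqrt Q).$$

After multiplying $\phi$ by a fixed polynomial, we may assume that its coefficients lie in $\mathcal O$. Then $\phi(\zeta)\in R_Q(C',rC)$ for some $C'$ independent of $t$. By Lemma 1, both $\deg\phi(\zeta)$ and $\deg\zeta$ lie in $(Q/e)\mathbb Z+O(1)$. Finally, $e$ divides $\ell$, and
$$\deg\phi(\xi)=\deg\phi(\zeta)-\deg\zeta+\deg\xi .\qquad∎$$

## 5. Proof of Theorem 1

**Reductions.** The conditions $\deg y\le a$ and $\deg\langle\Theta y\rangle\le-b$ are homogeneous linear equations over $k$ in the coefficients of $y$. So extending $k$ changes neither nondegeneracy nor $\omega=\omega(\Theta)$, and we may take $k$ algebraically closed. Multiplying $\Theta$ by a nonzero polynomial also changes neither. We may therefore work in the setting of Section 4.

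If $z$ is the polynomial part of $\Theta y$ with $y\neq0$, then some coordinate of $\Theta y-z$ is a nonzero element of $A_{\deg y+c}$. Its norm to $K$ is a nonzero polynomial. This gives $\omega\le\ell-1$, so $\omega$ is finite.

**Reformulation.** We claim that
$$\gamma:=\liminf_{t\to\infty}\frac{\nu_1(t)}t=\frac1{1+\omega}.\tag{10}$$
For $x=(y,z)\in k[T]^N$ with $y\neq0$, put $a=\deg y$ and $b=-\deg(\Theta y-z)$. Then $\|x\|_t=\max(a,t-b)$. Taking $t=a+b$ along a sequence with $a\to\infty$ and $b/a\to\omega$ gives $\gamma\le1/(1+\omega)$.

Conversely, let $x$ have norm $\nu_1(t)\le mt/N$. As $t\to\infty$, we have $y\ne0$ and $b\to\infty$. Also $a\to\infty$: for fixed $a_0$, the finite-dimensional spaces $\{y:\deg y\le a_0,\ \deg\langle\Theta y\rangle\le-b\}$ decrease with $b$ and have zero intersection, so they are eventually zero. Since $\max(a,t-b)\ge ta/(a+b)$, we get $\gamma\ge1/(1+\omega)$. This proves (10).

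It remains to show that $\gamma$ is rational.

**Finding a gap.** Choose $t_j\to\infty$ such that $\nu_i(t_j)/t_j\to\gamma_i$ for each $i$, with $\gamma_1=\gamma$. Then $\sum\gamma_i=m$. If all the $\gamma_i$ are equal, then $\gamma=m/N$ and we are done. Otherwise there is $r<N$ with
$$\gamma=\gamma_1=\dots=\gamma_r<\gamma_{r+1}.$$
Apply Theorem 5 at $t_j$ with $\eta=(\gamma_{r+1}-\gamma_r)/2$. It gives powers $Q_j$ and exterior products $\xi_j$. Passing to a subsequence, we may assume $t_j/Q_j\to\tau_0\in(0,\infty)$.

**The limit function.** For integers $t\ge0$, put $f_j(t)=\deg\big((\bigwedge^rB_t)\xi_j\big)$. Then
$$f_j(t)=\max_{0\le i\le r}(c_{j,i}+it).$$
Here $c_{j,i}$ is the largest degree of a coordinate of $(\bigwedge^rB_0)\xi_j$ involving exactly $i$ of the last $m$ indices. It is $-\infty$ if there is no such nonzero coordinate.

Apply Mahler's lemma to the image under $B_t$ of the rank $r$ module defining $\xi_j$. This gives the first inequality below. The ultrametric inequality gives the second:
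$$r\,\nu_1(t)\le f_j(t)\quad\text{for all }t,\qquad f_j(t_j)\le\nu_1(t_j)+\dots+\nu_r(t_j).\tag{11}$$

In particular, the numbers $c_{j,i}/Q_j$ are bounded above. Along a further subsequence they tend to limits $c_i\in\mathbb R\cup\{-\infty\}$. By Theorem 5(ii),
$$c_i\in\tfrac1\ell\mathbb Z\cup\{-\infty\}.$$
Put $f(\tau)=\max_i(c_i+i\tau)$. Take $t=\lfloor\tau Q_j\rfloor$ in (11), divide by $Q_j$, and let $j\to\infty$. We obtain
$$f(\tau)\ge r\gamma\tau\quad\text{for all }\tau>0,\qquad f(\tau_0)=r\gamma\tau_0 .$$

**Conclusion.** Suppose that a single index $i$ attains the maximum at $\tau_0$. Then $f(\tau)-r\gamma\tau$ is affine near $\tau_0$ and has a minimum there. Its slope is zero, so $\gamma=i/r$.

Otherwise two indices $i\ne i'$ attain the maximum. Then $\tau_0=(c_i-c_{i'})/(i'-i)$ is rational, and so is $\gamma=(c_i+i\tau_0)/(r\tau_0)$.

In both cases $\omega=1/\gamma-1$ is rational. ∎

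## 6. Proof of Theorem 3

Multiplying $\alpha$ by a nonzero polynomial does not change $w=w_n^*(\alpha)$, so we may assume that $\alpha$ is integral over $k[T]$. The number $w$ is finite by Liouville's inequality.

Choose algebraic $\beta_j$ of one degree $n'\le n$, with primitive minimal polynomials $P_j$, such that
$$h_j:=\deg_TP_j\to\infty,\qquad-\deg(\alpha-\beta_j)/h_j\to w+1 .$$
We may assume that $P_j(\alpha)\ne0$ and that $\beta_j$ is a root of $P_j$ nearest to $\alpha$. Writing $P_j(\alpha)=P_j(\alpha)-P_j(\beta_j)$ gives $\deg P_j(\alpha)\le-wh_j+o(h_j)$.

Take $\Theta=(\alpha,\dots,\alpha^{n'})$. Identify polynomials $R$ over $k[T]$ of degree at most $n'$ with vectors $(y,z)$, so that $R(\alpha)=\Theta y-z$. For $t_j=\lfloor(w+1)h_j\rfloor$ we have $\|P_j\|_{t_j}\le h_j+o(h_j)$.

Let $R\ne0$ be such a polynomial, not proportional to $P_j$, and put $\nu=\|R\|_{t_j}$. Then $\deg_TR\le\nu+O(1)$ and $\deg R(\alpha)\le\nu-t_j$.

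The resultant of $P_j$ and $R$, both taken with formal degree $n'$, is a nonzero polynomial. It equals the resultant of $P_j(\alpha+Y)$ and $R(\alpha+Y)$. One column of this Sylvester determinant has $P_j(\alpha)$ and $R(\alpha)$ as its only possibly nonzero entries. Expanding along that column gives
$$0\le n'\nu-(w+1-n')h_j+o(h_j),$$
uniformly in $R$.

Since $w+1-n'>n'$, the norm $\nu$ exceeds $\|P_j\|_{t_j}$ by a fixed positive multiple of $h_j$. Hence, for large $j$, the first vector of a basis reduced at $t_j$ is a constant multiple of $P_j$. Moreover $\nu_2(t_j)-\nu_1(t_j)\ge\eta t_j$ for a fixed $\eta>0$.

A reduced basis remains reduced over $\bar k$, so Theorem 5 applies with $r=1$. Write $P_j(\alpha+Y)=\sum_ip_{j,i}Y^i$. Each $p_{j,i}$ is a fixed linear form evaluated at $P_j$. So $h_j$, and the degrees of the nonzero $p_{j,i}$, lie in $(Q_j/\ell)\mathbb Z+O(\sqrt{Q_j})$, where $Q_j\asymp h_j$. By the Newton polygon,
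$$\deg(\alpha-\beta_j)=\min_{1\le i\le n'}\frac{\deg p_{j,0}-\deg p_{j,i}}i .$$
Along a subsequence, $h_j/Q_j$ therefore tends to a positive rational number and $\deg(\alpha-\beta_j)/Q_j$ tends to a rational number. The second limit divided by the first is $-(w+1)$, so $w$ is rational. ∎
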